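\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,fullpage,amsthm}
\usepackage{enumerate}
\DeclareMathOperator{\rank}{rank}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\reg}[1]{\|#1\|_{\mathrm{reg}}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Dimension reduction in curved Banach spaces:\\
Schatten classes, lattices, and $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Johnson--Lindenstrauss lemma for every Banach space which is
uniformly curved of power type in the sense of Pisier. This class
contains $L_p$ and the Schatten classes $S_p$ for $1<p<\infty$, all
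$\theta$-Hilbertian spaces, and all superreflexive lattices. If the
power type is $\theta$, then any $n$ points embed with distortion
$1+\e$ into a normed space of dimension
$O(\e^{-2/\theta}(\log n)^{2/\theta-1})$. For $\theta=1$ this is the
classical bound. The embedding is necessarily non-linear.
\smallskip

The target can itself be taken curved, of any power type less than
$\theta$, with the dimension still polylogarithmic. For such targets our
hypothesis is necessary. We also show that a Banach lattice admits
polylogarithmic dimension reduction if and only if it is superreflexive.
\end{abstract}

\section{Introduction}

The Johnson--Lindenstrauss lemma~\cite{jl} places any $n$ points of
Hilbert space in dimension $O(\e^{-2}\log n)$ with distortion $1+\e$.
Problem~3 of~\cite{jl} asks what happens in other Banach spaces. General
metrics need polynomial dimension even if the target norm may be chosen
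freely~\cite{mat}, and subsets of $L_1$ need polynomial dimension in
$\ell_1$~\cite{bc}. Lee, Mendel and Naor~\cite{lmn} took up the spaces in
between. Extending~\cite{cs}, they ruled out linear maps in $L_p$ for
$p\neq 2$. They also showed that the example of~\cite{bc} says nothing
about non-linear maps when $1<p<2$. This leads to three questions.
\begin{enumerate}[I{.}]
\item Which Banach spaces have all their $n$-point subsets embeddable,
with bounded distortion, in normed spaces of dimension $(\log n)^{O(1)}$?
\item Can the low dimensional target keep the convexity of the source?
\item Can one tell efficiently how many dimensions a given metric needs?
\end{enumerate}
The least dimension of a normed space which hosts a given metric was
studied by Linial, London and Rabinovich~\cite{llr}. See~\cite{icm} for a
survey.

The closest positive result is a recent theorem of OpenAI~\cite{oai}: for
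$1<p<\infty$, subsets of $L_p$ embed almost isometrically in $\ell_p^d$
with $d=n^{o(1)}$. Naor and Ren~\cite{nr} showed that $d=O(\log n)$ is
impossible there when $p>2$. Naor, Pisier and Schechtman~\cite{nps}
showed that the trace class $S_1$ has no dimension reduction into its own
subspaces. For $S_p$ with $p\neq2$ we know of no earlier bound of the
form $n^{o(1)}$, whatever the target norm.

\subsection{Results and techniques}

\noindent{\bf Curved spaces.} For a real matrix $T$, let $\|T\|$ be its
spectral norm, and let $\reg{T}$ be the spectral norm of the matrix
$(|T_{ij}|)$. Let $\|T\|_X$ be the norm of $T$ acting on $\ell_2(X)$.
Call a Banach space $X$ {\em $(\theta,K)$-curved}, where
$0\le\theta\le1\le K$, if every matrix satisfies
\begin{equation}\label{eq:curved}
\|T\|_X\le K\reg{T}^{1-\theta}\|T\|^\theta .
\end{equation}
In the notation of Pisier~\cite{memoir}, this says that
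$\Delta_X(\delta)\le K\delta^\theta$.

Every space is $(0,1)$-curved, and Hilbert space $H$ is $(1,1)$-curved.
Hence every complex interpolation space $[X_0,H]_\theta$ is
$(\theta,1)$-curved~\cite[Theorems 4.1.2 and 5.1.2]{bl}. We regard
complex spaces as real ones. Condition~\eqref{eq:curved} passes to
subspaces, quotients and $\ell_2$-sums, and it weakens as $\theta$
decreases. Pisier~\cite{memoir} proved that it holds for some $\theta>0$
exactly when $X$ is isomorphic to a subspace of a quotient of a
$\theta'$-Hilbertian space for some $\theta'>0$. Such spaces are
superreflexive. Throughout, $C$ and $c$ denote positive universal
constants.

\begin{theorem}\label{thm:main}
Let $X$ be $(\theta,K)$-curved, and let $0\le\sigma<\theta\le 1$,
$0<\e\le1$ and $n\ge2$. Every $n$-point subset of $X$ embeds with
distortion $1+\e$ into a $(\sigma,K)$-curved normed space of dimension at
most
$$
\left(\frac{\theta}{\theta-\sigma}\cdot
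\frac{CK(\log n)^{1-\theta}}{\e}\right)^{2/(\theta-\sigma)}\log n .
$$
In particular, dimension $(CK/\e)^{2/\theta}(\log n)^{2/\theta-1}$
suffices if the target norm is unrestricted.
\end{theorem}

Taking $\sigma>0$ addresses problem (II). The target then has an
equivalent uniformly convex norm, with constants that do not depend on
$n$. The spaces $L_p$ and $S_p$ are $(2/p^*,1)$-curved, where
$p^*=\max\{p,p/(p-1)\}$, so we get the following.

\begin{corollary}
For $1<p<\infty$, every $n$-point subset of $S_p$ or of $L_p$ embeds with
distortion $1+\e$ into a normed space of dimension at most
$(C/\e)^{p^*}(\log n)^{p^*-1}$.
\end{corollary}

By~\cite[Lemma 3.1]{lmn} and John's theorem, a linear map with bounded
distortion may need dimension $\Omega(n^{|2/p-1|})$, even with an
unrestricted target.

The proof of Theorem~\ref{thm:main} works with the matrix of slopes of
the norming functionals along all pairs of points. It combines three
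known tools.
\begin{itemize}
\item Pisier's description of uniformly curved spaces by real
interpolation~\cite{memoir} approximates this matrix by one that factors
through Hilbert space.
\item Random projection then reduces the rank, as in the theory of
approximate rank~\cite{ls}.
\item Electrical flows are localized~\cite{srs,gns}. To our knowledge,
the idea of using this fact for dimension reduction is due to~\cite{oai}.
\end{itemize}
The difficulty is that an approximating matrix need not consist of slopes
of functions, so it need not define a map. Our main step,
Proposition~\ref{prop:approx}, uses localization to make the
approximation among matrices of slopes. Applying it at all accuracies
simultaneously then produces the curved target.
\bigskip

\noindent{\bf Lattices and $L_1$.} For Banach lattices we answer problem
(I) completely.

\begin{theorem}\label{thm:lattice}
The following are equivalent for a Banach lattice $X$.
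\begin{enumerate}[(i)]
\item $X$ is superreflexive.
\item For every $\e>0$, the $n$-point subsets of $X$ embed with
distortion $1+\e$ into normed spaces of dimension $(\log n)^{O(1)}$.
\item For some $\alpha\ge1$, the $n$-point subsets of $X$ embed with
distortion $\alpha$ into normed spaces of dimension $(\log n)^{O(1)}$.
\end{enumerate}
\end{theorem}

For the implication from (iii) to (i) we show that $L_1$ fails (iii). The
possibility that $L_1$ satisfies (iii) is raised in~\cite{gap}.
\bigskip

\noindent{\bf Computing the dimension.} Let $k_\alpha(V)$ be the least
dimension of a normed space into which the metric space $V$ embeds with
distortion $\alpha$. Our method gives an approximate answer to problem
(III). It is the metric counterpart of the algorithm for approximate rank
in~\cite{ls}.

\begin{theorem}\label{thm:sdp}
For every $n$-point metric space $V$ and $\alpha\ge1$ there is a
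semidefinite program of polynomial size whose value $\Lambda$ satisfies,
for $0<\e\le1$,
$$
k_\alpha(V)\ge \frac{\Lambda^2}{\alpha^2}\qquad\text{and}\qquad
k_{(1+\e)\alpha}(V)\le \frac{C\Lambda^2\log n}{\e^2}.
$$
\end{theorem}

The target in Theorem~\ref{thm:main} depends on the point set and need
not be a subspace of $X$. So we do not determine the dimension needed to
embed subsets of $L_p$ into $\ell_p^d$, either for $p=1$ or for $p>1$. We
also do not prove that the exponent $2/\theta-1$ is optimal when
$\theta<1$.

\section{Embeddings as matrices of low rank}\label{sec:rank}

Let $(V,\rho)$ be a metric space with $n\ge2$ points. Let $E$ be the set
of its pairs, each with a fixed orientation. For a map $f$ from $V$ to a
vector space and $e=(x,y)\in E$, write
$$
\nabla f(e)=\frac{f(x)-f(y)}{\rho(x,y)},\qquad
\G=\{\nabla f:\ f:V\to\R\}\subseteq\R^E .
$$
A matrix $N\in\R^{E\times E}$ is a {\em gradient matrix} if each of its
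rows lies in $\G$. Let $\|N\|_\infty$ be the largest absolute value of an
entry. Let $\gamma_2(N)$ be the minimum of
$\max_a|u_a|\cdot\max_e|v_e|$ over all representations
$N(a,e)=\langle u_a,v_e\rangle$ by Euclidean vectors. It is a norm.

A gradient matrix defines a map. Write its rows as $\nabla f_a$, with all
$f_a$ vanishing at a fixed base point, and put
\begin{equation}\label{eq:F}
F_N(x)=(f_a(x))_{a\in E}.
\end{equation}
Then $\nabla F_N(e)$ is column $e$ of $N$. Thus $F_N$ takes values in the
column space of $N$, whose dimension is $\rank N$.

\begin{lemma}\label{lem:rank}
Let $N$ be a gradient matrix with $\gamma_2(N)\le\Lambda$, and let
$0<\eta\le\Lambda$. There is a gradient matrix $N'$ with
$$
\|N-N'\|_\infty\le\eta,\qquad \gamma_2(N')\le2\Lambda,\qquad
\rank N'\le C(\Lambda/\eta)^2\log n .
$$
\end{lemma}

\begin{proof}
Write $N(a,e)=\Lambda\langle u_a,v_e\rangle$ with $|u_a|,|v_e|\le1$.
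After projecting the $v_e$, we may assume that the $u_a$ span the ambient
space. Then $e\mapsto\langle u,v_e\rangle$ is a linear combination of
rows of $N$ for {\em every} vector $u$, so it lies in $\G$.

Put $\delta=\eta/(2\Lambda)$. The Johnson--Lindenstrauss lemma gives a
linear map $G$ of rank at most $C\delta^{-2}\log n$ which preserves, up
to a factor $1\pm\delta$, the squared lengths of the at most $n^4$
vectors $u_a$, $v_e$ and $u_a\pm v_e$. By polarization,
$|\langle Gu_a,Gv_e\rangle-\langle u_a,v_e\rangle|\le\delta$. Set
$$
N'(a,e)=\Lambda\langle Gu_a,Gv_e\rangle=\Lambda\langle G^*Gu_a,v_e\rangle .
$$
The first expression gives the three estimates. The second shows that
$N'$ is a gradient matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
Let $\Lambda$ be the minimum of $\gamma_2(N)$ over gradient matrices with
$\|N\|_\infty\le\alpha$ and $N(a,a)\ge1$ for all $a$. The constraints are
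linear, so this is a semidefinite program. Clearly $\Lambda\ge1$.

Suppose that $F:V\to Y$ satisfies $1\le\|\nabla F(e)\|\le\alpha$ for all
$e$, with $\dim Y=d$. Let $\varphi_a$ be a unit functional norming
$\nabla F(a)$. The matrix $\langle\varphi_a,\nabla F(e)\rangle$ is
feasible, and by John's theorem its $\gamma_2$ norm is at most
$\alpha\sqrt d$.

Conversely, apply Lemma~\ref{lem:rank} to an optimal $N$ with
$\eta=\e/3$. Every column of $N'$ has supremum norm in
$[1-\eta,\alpha+\eta]$. So $F_{N'}$ embeds $V$ in a subspace of
$\ell_\infty$ of dimension $\rank N'$, with distortion at most
$(1+\e)\alpha$.
\end{proof}

\section{The projection onto gradients}

For $\lambda\in(0,\infty)^E$ let $D_\lambda$ be the corresponding
diagonal matrix. Let $\Pi_\lambda$ be the orthogonal projection of $\R^E$
onto $D_\lambda^{1/2}\G$. This is the transfer current matrix of the
network with conductances $c_e=\lambda_e/\rho(e)^2$. The next lemma is
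due to Gurel-Gurevich, Nachmias and Sachdeva~\cite{gns}, improving the
bound $O(\log^2n)$ of~\cite{srs}. We include the heat kernel and entropy
argument for completeness.

\begin{lemma}\label{lem:loc}
For every $\lambda$ we have $\reg{\Pi_\lambda}\le2\log n$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi_\lambda$. For $e=(x,y)$ let
$(Qf)(e)=\sqrt{c_e}\,(f(x)-f(y))$, so that $\Pi$ projects onto the range
of $Q$. Since $\Pi$ is symmetric, it suffices to bound
$\sum_{e,e'}w_ew_{e'}|\Pi(e,e')|$ for a unit vector $w$ with positive
entries.

Define a probability measure on $V$ by
$m(x)=\frac12\sum_{e\ni x}w_e^2$, and put $L=D_m^{-1}Q^*Q$. The matrix
$p_t=e^{-tL}D_m^{-1}$ is the heat kernel of an irreducible chain which is
reversible for $m$. It is symmetric, and it is positive for $t>0$. Its
columns $p_t^z$ are probability densities with respect to $m$, and
$p_{2t}=p_tD_mp_t$.

The operator $\int_0^\infty Qp_tQ^*\,dt$ vanishes on $\ker Q^*$. It sends
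$Qf$ to $\int_0^\infty Qe^{-tL}Lf\,dt=Qf$. Hence it equals $\Pi$, and
replacing $t$ by $2t$ gives
\begin{equation}\label{eq:heat}
\sum_{e,e'}w_ew_{e'}|\Pi(e,e')|\le
2\sum_zm(z)\int_0^\infty\Big(\sum_ew_e\,|Qp_t^z(e)|\Big)^2dt .
\end{equation}
Let $h$ be a positive probability density. Then
$\sum_{e=(x,y)}w_e^2\,\frac{h(x)+h(y)}2=1$. By Cauchy--Schwarz, and since
the logarithmic mean is at most the arithmetic mean,
$$
\Big(\sum_ew_e|Qh(e)|\Big)^2\le
\sum_{e=(x,y)}c_e\frac{2(h(x)-h(y))^2}{h(x)+h(y)}
\le\langle Qh,Q\log h\rangle .
$$
For $h=p_t^z$ the right side is
$-\frac{d}{dt}\sum_xm(x)p_t^z(x)\log p_t^z(x)$. This entropy falls from
$\log(1/m(z))$ at $t=0$ to $0$ at $t=\infty$. So~\eqref{eq:heat} is at
most $2\sum_zm(z)\log(1/m(z))\le2\log n$.
\end{proof}

\section{Dimension reduction in curved spaces}

In this section $X$ is $(\theta,K)$-curved with $\theta>0$, and
$V\subseteq X$ has $n$ points. For $e=(x,y)$ let $x_e=(x-y)/\|x-y\|$, and
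choose a unit functional $\varphi_e$ with $\langle\varphi_e,x_e\rangle=1$.
Then
$$
M(a,e)=\langle\varphi_a,x_e\rangle
$$
is a gradient matrix with $\|M\|_\infty=1$ and with ones on the diagonal.
Put
$$
R=3K(2\log n)^{1-\theta},\qquad \Lambda(\eta)=\eta\,(R/\eta)^{1/\theta}.
$$
Note that $R\ge3$ and that $\Lambda(\eta)$ is non-increasing in $\eta$.

We use the classical description of the norm dual to $\gamma_2$ under the
pairing $\langle B,N\rangle=\sum_{a,e}B(a,e)N(a,e)$; see
\cite[Section 1]{memoir}. It states that $\gamma_2^*(B)\le s$ if and only
if $B=D_\mu^{1/2}TD_\lambda^{1/2}$ for some probability vectors
$\mu,\lambda$ and some matrix $T$ with $\|T\|\le s$.

\begin{proposition}\label{prop:approx}
For every $\eta>0$ there is a gradient matrix $N$ with
$\|M-N\|_\infty\le\eta$ and $\gamma_2(N)\le\Lambda(\eta)$.
\end{proposition}

\begin{proof}
Suppose not. By separation there is a matrix $B$ with
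$\sum_{a,e}|B(a,e)|=1$ and
\begin{equation}\label{eq:sep}
\langle B,M\rangle>\eta+\Lambda(\eta)s,\qquad\text{where}\quad
s=\max\{\langle B,N\rangle:\ N\text{ gradient},\ \gamma_2(N)\le1\}.
\end{equation}
By Hahn--Banach there is a matrix $B'$ with $\gamma_2^*(B')\le s$ which
agrees with $B$ on gradient matrices. In particular, every row of $B-B'$
is orthogonal to $\G$. Write $B'=D_{\mu'}^{1/2}T'D_{\lambda'}^{1/2}$,
where $\mu',\lambda'$ are probability vectors and $\|T'\|\le s$.

Let $\mu''$ and $\lambda''$ be the row and column sums of $(|B(a,e)|)$.
Let $\mu$ be the average of $\mu'$, $\mu''$ and the uniform probability
vector, and define $\lambda$ in the same way. Set
$$
S=D_\mu^{-1/2}BD_\lambda^{-1/2},\qquad
S'=D_\mu^{-1/2}B'D_\lambda^{-1/2}.
$$
Since $\mu'\le3\mu$ and $\lambda'\le3\lambda$, we have $\|S'\|\le3s$.
Also $\reg{S}\le3$, because for $\xi,\zeta\in\R^E$ Cauchy--Schwarz gives
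$$
\sum_{a,e}|B(a,e)|\frac{|\xi_a|}{\sqrt{\mu_a}}\frac{|\zeta_e|}{\sqrt{\lambda_e}}
\le\Big(\sum_a\frac{\mu''_a}{\mu_a}\xi_a^2\Big)^{1/2}
\Big(\sum_e\frac{\lambda''_e}{\lambda_e}\zeta_e^2\Big)^{1/2}
\le3|\xi||\zeta| .
$$

The rows of $S-S'$ are orthogonal to $D_\lambda^{1/2}\G$. So $S$ and $S'$
become the same matrix after projection:
$$
T:=S\Pi_\lambda=S'\Pi_\lambda .
$$
The first formula and Lemma~\ref{lem:loc} give $\reg{T}\le6\log n$. The
second gives $\|T\|\le3s$. By~\eqref{eq:curved}, $\|T\|_X\le Rs^\theta$.

The rows of $D_\mu^{1/2}MD_\lambda^{1/2}$ are fixed by $\Pi_\lambda$.
Therefore
$$
\langle B,M\rangle=\big\langle T,D_\mu^{1/2}MD_\lambda^{1/2}\big\rangle
=\sum_a\Big\langle\sqrt{\mu_a}\,\varphi_a,\ \sum_eT(a,e)\sqrt{\lambda_e}\,x_e\Big\rangle
\le\|T\|_X\le Rs^\theta .
$$
Comparing with~\eqref{eq:sep}, we first get $s>(\eta/R)^{1/\theta}$, and
then
$$
\Lambda(\eta)<Rs^{\theta-1}\le R(R/\eta)^{(1-\theta)/\theta}=\Lambda(\eta).
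$$
This is a contradiction.
\end{proof}

Together with Lemma~\ref{lem:rank}, this already reduces the dimension.
To control the geometry of the target, we show that the approximation
error factors through a curved space with small norm.

\begin{lemma}\label{lem:factor}
Let $0<\sigma<1$ and $b>0$, and let $A$ be a matrix with
$\|A\|_\infty^{1-\sigma}\gamma_2(A)^\sigma\le b$. There are a
$(\sigma,1)$-curved space $Z$, functionals $\psi_a\in Z^*$ and vectors
$z_e\in Z$, all of norm at most $\sqrt b$, such that
$A(a,e)=\langle\psi_a,z_e\rangle$.
\end{lemma}

\begin{proof}
We may assume $A\neq0$. Write $A(a,e)=\langle u_a,v_e\rangle$ in $\R^k$,
where $|u_a|\le1$, $|v_e|\le\gamma_2(A)$, and the $u_a$ span $\R^k$. Let
$Z_0$ be $\mathbb C^k$ with the norm $\max_a|\langle u_a,z\rangle|$, let
$H$ be $\mathbb C^k$ with the Euclidean norm, and put
$Z=[Z_0,H]_\sigma$.

Each $u_a$ is a functional of norm at most $1$ on $Z_0$ and on $H$, hence
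on $Z$. Also
$\|v_e\|_Z\le\|v_e\|_{Z_0}^{1-\sigma}|v_e|^\sigma\le b$. Take the real
parts of the functionals and rescale.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\tau=1-\sigma/\theta$, and define $\eta$ by
$$
(\eta/R)^\tau=\frac{\tau\e}{24R}.
$$
Since $\tau\le1$, we have $\eta\le\e/24$. Let $\eta_k=2^{-k}\eta$ for
$k\ge0$, and let $M_k$ be given by Proposition~\ref{prop:approx} with
accuracy $\eta_k$. Lemma~\ref{lem:rank} applied to $M_0$ gives a gradient
matrix $N$ with $\|N-M_0\|_\infty\le\eta$,
$\gamma_2(N)\le2\Lambda(\eta)$ and
$$
\rank N\le C\Big(\frac R\eta\Big)^{2/\theta}\log n
=C\Big(\frac{24R}{\tau\e}\Big)^{2/(\theta-\sigma)}\log n .
$$
This is the asserted bound on the dimension. It remains to put a suitable
norm on the column space $Y$ of $N$, where the map $F_N$
of~\eqref{eq:F} takes its values.

We have $\|N-M\|_\infty\le2\eta$. If $\sigma=0$, give $Y$ the supremum
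norm. The distortion is then at most $(1+2\eta)/(1-2\eta)\le1+\e$.

Now suppose $\sigma>0$. Put $A_0=N-M_0$, and $A_k=M_{k-1}-M_k$ for
$k\ge1$. Then
$$
N=M+\sum_{k\ge0}A_k,\qquad \|A_k\|_\infty\le3\eta_k,\qquad
\gamma_2(A_k)\le3\Lambda(\eta_k).
$$
So Lemma~\ref{lem:factor} applies to $A_k$ with
$$
b_k=3\eta_k^{1-\sigma}\Lambda(\eta_k)^\sigma=3R(\eta_k/R)^\tau .
$$
Since $1-2^{-\tau}\ge\tau/2$,
$$
\sum_{k\ge0}b_k\le\frac{6R}\tau\Big(\frac\eta R\Big)^\tau=\frac\e4 .
$$

Let $Z_k$, $\psi_a^k$ and $z_e^k$ be the resulting spaces, functionals
and vectors. The $\ell_2$-sum $W=X\oplus Z_0\oplus Z_1\oplus\cdots$ is
$(\sigma,K)$-curved. Put
$$
w_e=(x_e,z_e^0,z_e^1,\ldots)\in W,\qquad
\Psi_a=(\varphi_a,\psi_a^0,\psi_a^1,\ldots)\in W^* .
$$
These have norm at most $\kappa=\sqrt{1+\e/4}$, and
$\langle\Psi_a,w_e\rangle=N(a,e)$.

The linear map $w\mapsto(\langle\Psi_a,w\rangle)_{a\in E}$ sends the span
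of the $w_e$ onto $Y$. Give $Y$ the quotient norm. As a quotient of a
subspace of $W$, it is $(\sigma,K)$-curved. The vector $\nabla F_N(e)$ is
the image of $w_e$, so its norm is at most $\kappa$. Every preimage $w$
of it satisfies $\langle\Psi_e,w\rangle=N(e,e)\ge1-2\eta$, so its norm is
at least $(1-2\eta)/\kappa$. The distortion of $F_N$ is therefore at most
$(1+\e/4)/(1-\e/12)\le1+\e$.
\end{proof}

\begin{remark}
The hypothesis of Theorem~\ref{thm:main} is necessary for curved targets.
Suppose that all finite subsets of $X$ embed with distortion $\alpha$
into $(\sigma,K)$-curved spaces, where $\sigma>0$. Then $X$ embeds with
distortion $\alpha$ into an ultraproduct of such spaces. The ultraproduct
is $(\sigma,K)$-curved, hence reflexive. Differentiating on finite
dimensional subspaces gives linear embeddings with distortion $\alpha$.
So $X$ is $(\sigma,\alpha K)$-curved.
\end{remark}

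\section{$L_1$ and Banach lattices}

Our lower bound is a discrete form of an argument from the linear theory
of $L_1$; compare~\cite{fjs}. It uses Pisier's estimate for the
Rademacher projection~\cite[Chapter 14]{ms}. If $\dim Y=d$ and
$g:\{-1,1\}^r\to Y$ takes values in the unit ball, then for independent
uniform $\omega,\delta\in\{-1,1\}^r$,
\begin{equation}\label{eq:rad}
\E_\delta\big\|\E_\omega\langle\omega,\delta\rangle g(\omega)\big\|\le C\log(d+1).
\end{equation}

\begin{proposition}\label{prop:l1}
For every $r\ge2$ there is a set $V_r\subseteq\ell_1$ with
$\log|V_r|\le Cr^2$, such that every embedding of $V_r$ into a
$d$-dimensional normed space has distortion at least
$c\sqrt r/\log(d+1)$.
\end{proposition}

\begin{proof}
Let $\mathbb T=(\R/2r\Z)^r$. For $t\in[0,1]$ and $z\in\mathbb T$ put
$$
x(t,z)=\big(\lfloor t+\langle\omega,z\rangle\rfloor \bmod 2r\big)_{\omega\in\{-1,1\}^r}.
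$$
Let $V_r$ be the set of these points. The distance between two of them is
the average over $\omega$ of their distances in the cycle $\Z/2r\Z$. This
cycle is isometric to a subset of $\ell_1^r$, so $V_r$ is isometric to a
subset of $\ell_1^{r2^r}$.

For $z\in[0,2r]^r$, the point $x(t,z)$ is determined by the position of
$(t,z)$ relative to the hyperplanes $t+\langle\omega,z\rangle=k$, where
$k$ is an integer with $|k|\le2r^2+1$. There are $H=2^r(4r^2+3)$ such
hyperplanes. They cut $\R^{r+1}$ into at most $(2H+1)^{r+1}$ faces, so
$\log|V_r|\le Cr^2$.

Let $F:V_r\to Y$ be $1$-Lipschitz and contract distances by at most
$\alpha$, where $\dim Y=d$. Define
$$
f(z)=\int_0^1F(x(t,z))\,dt .
$$
This function is Lipschitz, because
$\int_0^1|\lfloor t+u\rfloor-\lfloor t+v\rfloor|\,dt=|u-v|$. It also
satisfies $\|f(z)-F(x(0,z))\|\le1$.

For $\delta\in\{-1,1\}^r$, the distance between $x(0,z+\delta)$ and
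$x(0,z)$ is $\E_\omega|\langle\omega,\delta\rangle|$. By Khintchine's
inequality this is at least $\sqrt{r/2}$. Hence
\begin{equation}\label{eq:far}
\|f(z+\delta)-f(z)\|\ge\frac{\sqrt{r/2}}\alpha-2 .
\end{equation}

For almost every $z$, the fractional parts $\{\langle\omega,z\rangle\}$
are nonzero and distinct. Fix such a $z$. As $t$ runs through $[0,1]$,
coordinate $\omega$ of $x(t,z)$ moves once, by one step, at time
$1-\{\langle\omega,z\rangle\}$. No other coordinate moves at that time.
So the corresponding jump of $F(x(t,z))$ equals $2^{-r}g(\omega)$ for
some $g(\omega)\in Y$ with $\|g(\omega)\|\le1$. Thus
$$
f(z)=F(x(0,z))+\E_\omega\{\langle\omega,z\rangle\}\,g(\omega).
$$
Both $F(x(0,z))$ and $g$ are unchanged by small perturbations of $z$.
Therefore $Df(z)\delta=\E_\omega\langle\omega,\delta\rangle g(\omega)$.

Now integrate along the segment from $z$ to $z+\delta$, and average over
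$\delta$ and over $z\in\mathbb T$. Translation invariance
and~\eqref{eq:rad} give
$$
\E_{z,\delta}\|f(z+\delta)-f(z)\|\le\E_{z,\delta}\|Df(z)\delta\|\le C\log(d+1).
$$
Comparing with~\eqref{eq:far} finishes the proof.
\end{proof}

Thus some $n$-point subsets of $L_1$ need dimension at least
$\exp(c(\log n)^{1/4}/\alpha)-1$ for distortion $\alpha$, in every normed
space.

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
We use three known facts.
\begin{itemize}
\item A Banach space has type greater than $1$ unless it contains the
spaces $\ell_1^m$ uniformly~\cite{ms}.
\item A Banach lattice is superreflexive if and only if it has type
greater than $1$~\cite[Section 1.f]{lt}.
\item The complexification of a separable superreflexive lattice is
isomorphic to $[X_0,H]_\theta$ for some $\theta>0$~\cite{lattices}.
\end{itemize}
Condition~\eqref{eq:curved} involves only finitely many vectors at a
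time. So the third fact shows that every superreflexive lattice is
$(\theta,K)$-curved for some $\theta>0$ and some $K$.
Theorem~\ref{thm:main} then shows that (i) implies (ii). Clearly (ii)
implies (iii).

If $X$ is not superreflexive, then by the first two facts it contains all
the sets $V_r$ with bounded distortion. By Proposition~\ref{prop:l1},
(iii) fails.
\end{proof}

\begin{remark}
The exponent in Theorem~\ref{thm:main} must deteriorate as $\theta\to0$
in any bound which is uniform in $n$. Take $\theta=1/r$ and
$1/p=1-\theta/2$. Then $\ell_1^{r2^r}$ is $2$-isomorphic to the
$(\theta,1)$-curved space $\ell_p^{r2^r}$. By
Proposition~\ref{prop:l1}, a bound of the form
$(C\theta^{-1}\log n)^{q(\theta)}$ for distortion $2$ requires
$q(\theta)\ge c\,\theta^{-1/2}/\log(1/\theta)$.
\end{remark}

\end{document}
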